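\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Potential estimates and the symmetric gradient]{Failure of nonlinear potential estimates for systems with the symmetric gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the system
\[
-\dv\bigl(|Eu|^{p-2}Eu\bigr)=f \text{ in }\Omega\subseteq\R^n,
\]
where $Eu$ is the symmetric gradient. We ask whether $u$ is controlled by the mass of $f$ and by its Wolff and Riesz potentials, as it is for the $p$-Laplacian. The answer is negative for every $1<p<5/4$ and every $n\ge2$. On any bounded domain there are smooth data tending to zero in $L^q$, for some $q>1$, whose Dirichlet solutions have strains tending to infinity on sets of measure bounded below. The cause is a self-equilibrated planar load whose stress decays more slowly than $1/|x|$. We also obtain explicit counterexamples for the $p$-Stokes system in high dimensions.
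\end{abstract}

\keywords{Symmetric gradient, measure data, Wolff potentials, $p$-Stokes system, Saint-Venant's principle}
\subjclass[2020]{Primary 35J92, 31C45. Secondary 35J47, 74G50, 76A05}
\maketitle

\section{Introduction}

\subsection{} This paper concerns the size of solutions to quasilinear systems involving the symmetric gradient, when only the distribution of mass of the datum is known. Let $\Omega\subseteq\R^n$ be open, $n\ge 2$, and let $1<p<n$. For $u:\Omega\to\R^n$ put $Eu=\frac12(Du+Du^T)$, and for a matrix $\xi$ put $\A(\xi)=|\xi|^{p-2}\xi$. Our model is the \textit{symmetric $p$-Laplace system}
\begin{equation}\label{sym}
-\dv\A(Eu)=f ,
\end{equation}
which describes a power-law solid under the load $f$. Its incompressible counterpart is the \textit{$p$-Stokes system}
\begin{equation}\label{stokes}
-\dv\A(Eu)+\nabla\pi=f,\qquad \dv u=0 .
\end{equation}

When $Eu$ is replaced by $Du$, the theory of (\ref{sym}) with $L^1$ or measure data rests on three estimates. The first concerns solutions vanishing on $\partial\Omega$:
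\begin{equation}\label{BG}
\bigl\||Eu|^{p-1}\bigr\|_{L^{\frac n{n-1},\infty}(\Omega)}\le C\|f\|_{L^1(\Omega)} .
\end{equation}
For the $p$-Laplacian this goes back to Boccardo and Gallou\"et \cite{BG}. It holds for all $1<p<n$, both for equations \cite{B6} and for systems \cite{DHM}, and it is the source of compactness when $f$ is approximated by smooth data. The other two estimates are local. With $B=B(x,R)$ and some $\gamma>0$, they read
\begin{align}
|u(x)|&\le C\,\mathbf W^R_{1,p}f(x)+C\Bigl(\frac1{|B|}\int_B|u|^\gamma\Bigr)^{1/\gamma},\label{W}\\
|Eu(x)|^{p-1}&\le C\,\mathbf I^R_{1}f(x)+C\Bigl(\frac1{|B|}\int_B|Du|^\gamma\Bigr)^{(p-1)/\gamma}.\label{I}
\end{align}
The Wolff and Riesz potentials appearing here are defined in (\ref{pots}) below. For the $p$-Laplacian, (\ref{W}) is due to Kilpel\"ainen and Mal\'y \cite{KM}. For (\ref{I}) see Kuusi and Mingione \cite{KM13}, and \cite{DZ,NP} for $p$ near $1$. Vectorial versions are in \cite{KM18}, and second order estimates were recently obtained in \cite{DKM}.

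These results rely on testing with truncations of the solution. That step is unavailable for (\ref{sym}) and (\ref{stokes}), because the symmetric gradient of a truncation involves all of $Du$. The known results for the symmetric gradient are accordingly of a different kind. Bul\'\i\v cek, Burczak and Schwarzacher \cite{BBS} treat very singular forces for laws which are linear at infinity. M\^indril\u a and Schwarzacher \cite{MS} treat (\ref{stokes}) with $f\in W^{-1,q}$ and $q$ slightly below $p'$. Ma, Zhang and Zhou \cite{MZZ} prove pointwise bounds by potentials of data in divergence form. To our knowledge it has remained open whether (\ref{BG})--(\ref{I}) extend to (\ref{sym}) and (\ref{stokes}), and no exponent was known for which one of them fails. We show that they do not extend.

\subsection{} To explain the obstruction, let $n=2$. The estimates above say that no load has a larger far field than a point force of the same mass, whose stress is of order $1/|x|$. In linear elasticity a load with no resultant has a far field of strictly smaller order. This is a form of Saint-Venant's principle, see \cite{St}.

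Now take $p=5/4$ and consider, in polar coordinates,
\begin{equation}\label{border}
U=r^{-3}\bigl(\cos2\theta\,e_r-\tfrac12\sin2\theta\,e_\theta\bigr),\qquad EU=-3r^{-4}\cos2\theta\;e_r\otimes e_r .
\end{equation}
The stress $\A(EU)$ is purely radial and of degree $-1$, so it is divergence free away from the origin. Radial stress fields of this type are classical for power-law materials, see Arutiunian \cite{Ar}. The field (\ref{border}) is as large as that of a point force, although by symmetry it carries no force at all. We will see that when $p<5/4$ there are force-free fields which are \textit{larger} at infinity than that of a point force.

\subsection{An example theorem} We postpone the general statements to Section \ref{main}, and give here the planar result on which they are based.

\begin{thm}\label{intro}
Let $1<p<5/4$. There exist $\delta\in(0,1)$, $q>1$, a compactly supported $f\in L^q(\R^2)$ with zero resultant force and moment, and a solution $u\in C^{1,1}(\R^2)$ of \textup{(\ref{sym})} with $Du\in L^p(\R^2)$, such that for all $R\ge2$
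\[
\max_{|x|=R}|u|=c_1R^{\frac{p-2+\delta}{p-1}},\qquad \max_{|x|=R}|Eu|^{p-1}=c_2R^{\delta-1}.
\]
Here $c_1,c_2>0$, and both exponents are negative.
\end{thm}

The Wolff and Riesz potentials of $f$ decay at the rates corresponding to $\delta=0$. Hence they do not control $u$.

\begin{rem}
Outside the support of $f$, the solution $u$ is homogeneous. Separated solutions for power-law solids are familiar from fracture mechanics \cite{Hu,RR}. Here we need a periodic solution of a nonlinear fourth order eigenvalue problem, with the eigenvalue in a prescribed interval. We find it by computing a winding number at the two ends of that interval. At one end the system decouples, and at the other it has an energy identity.
\end{rem}

\begin{rem}
The phenomenon differs from Serrin's pathological solutions \cite{Se} and from the very weak solutions of Colombo and Tione \cite{CT}. The solution in Theorem \ref{intro} is an energy solution with Lipschitz gradient. Moreover, its homogeneous part is \textit{less} singular at the origin than a point force. For this reason it can be produced by loads of arbitrarily small mass.
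\end{rem}

Our results disprove (\ref{BG})--(\ref{I}) as statements about the whole range $1<p<n$, but they do not determine all the exponents for which these estimates hold. We leave the following question open.

\begin{ques}
Are \textup{(\ref{BG})--(\ref{I})} valid for \textup{(\ref{sym})} in the plane when $5/4<p<2$? Are they valid for \textup{(\ref{stokes})} when $n=2$ or $3$ and $p<2$?
\end{ques}

\subsection{} Section \ref{main} contains the precise statements. Section \ref{prelim} fixes notation and introduces the homogeneous solutions, called slow profiles, from which all our examples are built. In Section \ref{eigen} we construct a slow profile in the plane. Sections \ref{pointwise} and \ref{dirichlet} deduce the failure of the pointwise and of the global estimates. The $p$-Stokes system is treated in Section \ref{incomp}, and a lemma on ordinary differential equations is proved in the appendix.

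\section{Main results}\label{main}

For $0<R\le\infty$ the potentials of $f$ are
\begin{equation}\label{pots}
\begin{split}
\mathbf W^R_{1,p}f(x)&=\int_0^R\Bigl(\frac1{t^{n-p}}\int_{B(x,t)}|f|\Bigr)^{1/(p-1)}\frac{dt}t,\\
\mathbf I^R_1f(x)&=\int_0^R\Bigl(\frac1{t^{n-1}}\int_{B(x,t)}|f|\Bigr)\frac{dt}t .
\end{split}
\end{equation}
Our first theorem shows that a single solution violates both pointwise estimates, whatever constants are allowed in them.

\begin{thm}[Pointwise bounds]\label{thmA}
Let $n\ge2$ and $1<p<5/4$. There is a solution $u\in C^{1,1}(\R^n)$ of \textup{(\ref{sym})}, with $f\in L^q_{\mathrm{loc}}(\R^n)$ for some $q>1$, which has the following property. For all $C,\gamma\in(0,\infty)$ there is a ball $B(x,R)$ for which both \textup{(\ref{W})} and \textup{(\ref{I})} are false.
\end{thm}

Next we turn to the Dirichlet problem, where the failure is not confined to the endpoint space in (\ref{BG}).

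\begin{thm}[The Dirichlet problem]\label{thmB}
Let $n\ge2$ and $1<p<5/4$, and let $\Omega\subset\R^n$ be a nonempty bounded open set. There exist $q>1$, $c>0$ and $f_j\in C_0^\infty(\Omega)$ such that the weak solutions $u_j$ of \textup{(\ref{sym})} with datum $f_j$ and zero boundary values satisfy
\begin{equation}\label{blow}
\|f_j\|_{L^q(\Omega)}\to0,\qquad \bigl|\{x\in\Omega:\ |Eu_j(x)|>j\}\bigr|\ge c\quad\text{for all }j .
\end{equation}
\end{thm}

Thus no Lebesgue or Lorentz quasi-norm of the strain or the stress is bounded in terms of $\|f\|_{L^1}$, or even of $\|f\|_{L^q}$. The usual approximation scheme has no compactness, already for the datum $0$. We do not claim that distributional solutions fail to exist.

Finally we state the incompressible version.

\begin{thm}[The $p$-Stokes system]\label{thmC}
For each even $d\ge10$ there is $p_d\in(1,2)$ such that, for $p=p_d$ and with \textup{(\ref{stokes})} in place of \textup{(\ref{sym})}:

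\textup{(i)} the conclusion of Theorem \ref{thmA} holds in every dimension $n\ge d$;

\textup{(ii)} the conclusion of Theorem \ref{thmB} holds in dimension $n=d$.

\noindent Moreover $p_d\to\sqrt2$ as $d\to\infty$.
\end{thm}

\section{Preliminaries}\label{prelim}

\subsection{Notation} From now on $1<p<2$ and $m=1/(p-1)$. The inverse of $\A$ is $\sigma\mapsto|\sigma|^{m-1}\sigma$. Matrices carry the Euclidean norm and the inner product $\xi:\eta$, and the divergence of a matrix field is taken row by row. We write $B_r=B(0,r)$. The symbol $\lesssim$ hides constants which do not depend on the parameters $\eps$, $\rho$, $\tau$, $L$ introduced below.

We fix a smooth function $\chi$, on whichever Euclidean space is needed, with $\chi=0$ on $B_1$ and $\chi=1$ outside $B_2$.

\subsection{Notions of solution}\label{notions} Let $\Omega$ be bounded. Denote by $\mathcal V$ the closure in $W^{1,p}$ of the fields in $C_0^\infty(\Omega)$, taken divergence free in the case of (\ref{stokes}). By Korn's inequality and strict convexity, for each $f\in W^{-1,p'}(\Omega)$ there is a unique $v\in\mathcal V$ with
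\[
\int_\Omega\A(Ev):E\varphi=\langle f,\varphi\rangle\quad\text{for all }\varphi\in\mathcal V .
\]
We call $v$ the \textit{weak solution with zero boundary values}. Solutions in $\R^n$ or $\R^n\setminus\{0\}$ are understood in the sense of distributions.

We will use two elementary facts to show that a datum is a function. First, if $F$ is a Lipschitz matrix field and $|F|^{p-2}$ is integrable, then $\A(F)$ has integrable weak derivatives and
\begin{equation}\label{chain}
|D\A(F)|\le C|F|^{p-2}|DF| .
\end{equation}
This follows by letting $\eta\to0$ in $(\eta+|F|^2)^{(p-2)/2}F$. Second, if a \textit{continuous} field has integrable divergence on each side of a smooth hypersurface, then its distributional divergence has no part on the hypersurface.

\subsection{Consequences of monotonicity} Put $\mathcal M(\xi,\eta)=(\A(\xi)-\A(\eta)):(\xi-\eta)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mono}
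\mathcal M(\xi,\eta)\ge\bigl(|\xi|^{p-1}-|\eta|^{p-1}\bigr)\bigl(|\xi|-|\eta|\bigr).
\end{equation}
Suppose that $f_i\to f$ in $W^{-1,p'}(\Omega)$. The corresponding weak solutions $v_i$ are bounded in $\mathcal V$, so $\int\mathcal M(Ev_i,Ev)\to0$. By (\ref{mono}),
\begin{equation}\label{stab}
|Ev_i|\to|Ev|\quad\text{in measure.}
\end{equation}
The next lemma is a comparison estimate which only sees the energy on the support of the error.

\begin{lem}\label{compare}
Let $v,w\in W^{1,p}(\Omega)$, and let $H\in L^{p'}(\Omega)$ vanish outside a measurable set $Z$. If $\int_\Omega\mathcal M(Ew,Ev)=\int_\Omega H:E(w-v)$, then
\[
\int_{\{|Ev|\le|Ew|/2\}}|Ew|^p\le C(p)\int_Z\bigl(|H|^{p'}+|Ew|^p\bigr).
\]
\end{lem}

\begin{proof}
By (\ref{mono}), $\mathcal M(\xi,\eta)\ge c|\xi|^p$ if $|\eta|\le|\xi|/2$, and $\mathcal M(\xi,\eta)\ge c|\eta|^p$ if $|\eta|\ge2|\xi|$. The second bound shows that $|\xi-\eta|^p\le C(\mathcal M(\xi,\eta)+|\xi|^p)$ for all $\xi,\eta$. Young's inequality then gives
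\[
\int_\Omega\mathcal M(Ew,Ev)\le\frac12\int_\Omega\mathcal M(Ew,Ev)+C\int_Z\bigl(|H|^{p'}+|Ew|^p\bigr).
\]
We absorb the first term on the right and apply the first bound.
\end{proof}

\subsection{Slow profiles}

\begin{defn}\label{slow}
Let $d\ge2$. A \textit{slow profile} for (\ref{sym}) in $\R^d$ is a solution $U\in C^{1,1}_{\rm loc}(\R^d\setminus\{0\})$ of (\ref{sym}) with $f=0$, which is homogeneous of degree $-\kappa<0$, has $EU\not\equiv0$, and satisfies
\begin{equation}\label{expo}
\delta:=d-1-(p-1)(\kappa+1)>0,\qquad \omega:=p(\kappa+1)-d>0 .
\end{equation}
Slow profiles for (\ref{stokes}) are defined in the same way. In that case we also require that $\kappa\ne d-1$ and that the pressure $\Pi$ be smooth in $\R^d\setminus\{0\}$.
\end{defn}

The stress of a slow profile has degree $1-d+\delta$, and its energy density has degree $-d-\omega$. We now remove the singularity at the origin by means of a compactly supported load.

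\begin{lem}\label{fill}
Let $U$ be a slow profile in $\R^d$, and let $1<q<1/(2-p)$. There exist $\tilde U,u_0\in C^{1,1}(\R^d)$, both equal to $U$ outside $B_2$ and divergence free in the case of \textup{(\ref{stokes})}, such that:

\textup{a)} $\tilde U=0$ in $B_1$;

\textup{b)} $|Eu_0|^{p-2}\in L^q(B_2)$;

\textup{c)} $u_0$ solves the system in $\R^d$ with a datum $f_0\in L^q(\R^d)$ supported in $\overline{B}_2$.
\end{lem}

\begin{proof}
For (\ref{sym}) take $\tilde U=\chi U$. For (\ref{stokes}), the skew-symmetric field
\[
\Psi=\frac{U\otimes x-x\otimes U}{d-1-\kappa}
\]
satisfies $\dv\Psi=U$, and we take $\tilde U=\dv(\chi\Psi)=\chi U+\Psi\nabla\chi$.

Let $Jx=(-x_2,x_1,0,\dots,0)$ and $\psi=(4-|x|^2)_+^2\,Jx$. This field is $C^{1,1}$ and divergence free, and
\[
|E\psi|=2\sqrt2\,(4-|x|^2)\,|x|\,|Jx|\quad\text{in }B_2 .
\]
Put $\alpha=(2-p)q<1$. In polar coordinates one sees that $|E\psi|^{-\alpha}\in L^1(B_2)$. For matrices $\xi$ and $\eta\neq0$ there is $t_0\in\R$ with $|\xi+t\eta|\ge|\eta|\,|t-t_0|$ for all $t$. Therefore
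\[
\int_0^1\!\int_{B_2}|E\tilde U+tE\psi|^{-\alpha}\,dx\,dt\le C\int_{B_2}|E\psi|^{-\alpha}dx<\infty .
\]
So b) holds with $u_0=\tilde U+t\psi$ for almost every $t\in(0,1)$. Part c) follows from b) and the two facts in Section \ref{notions}; in the case of (\ref{stokes}) we take $\chi\Pi$ as the pressure.
\end{proof}

\section{A nonlinear eigenvalue problem}\label{eigen}

This section contains the main construction of the paper.

\begin{thm}\label{profile}
Let $1<p<5/4$. Then \textup{(\ref{sym})} has a slow profile $U$ in $\R^2$. Furthermore $\A(EU)=\cof D^2\phi$ for a function $\phi\in C^2(\R^2\setminus\{0\})$ which is homogeneous of degree $1+\delta$.
\end{thm}

\subsection{Reduction to a shooting problem} The hypothesis on $p$ means that $m>4$. Let
\[
\delta_*=\frac{m-1}{m+1},\qquad 0\le\delta\le\delta_*,\qquad \kappa=m(1-\delta)-1 .
\]
Then $\kappa>0$, and $\kappa=\delta$ when $\delta=\delta_*$. Since $p(\kappa+1)=(m+1)(1-\delta)$, the conditions (\ref{expo}) with $d=2$ amount to $0<\delta<\delta_*$.

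We look for a displacement and a stress of the form
\begin{gather*}
U=r^{-\kappa}\bigl(Xe_r+Ye_\theta\bigr),\\
\sigma=r^{\delta-1}\bigl(P\,e_r\otimes e_r+S\,e_\theta\otimes e_\theta+T\,(e_r\otimes e_\theta+e_\theta\otimes e_r)\bigr),
\end{gather*}
where $X,Y,P,S,T$ are functions of $\theta$. The $rr$, $\theta\theta$ and $r\theta$ components of $r^{\kappa+1}EU$ are
\[
-\kappa X,\qquad X+Y',\qquad \tfrac12\bigl(X'-(\kappa+1)Y\bigr).
\]
Hence the equations $EU=|\sigma|^{m-1}\sigma$ and $\dv\sigma=0$ become
\begin{equation}\label{ode}
\begin{cases}
X'=(\kappa+1)Y+2bT, &\quad S'=-(1+\delta)T,\\
Y'=-X+bS, &\quad T'=S-\delta P,
\end{cases}
\end{equation}
together with
\begin{equation}\label{alg}
bP=-\kappa X,\qquad b=(P^2+S^2+2T^2)^{(m-1)/2}.
\end{equation}
For fixed $S$ and $T$, the map $P\mapsto bP$ is an increasing bijection of $\R$. So (\ref{alg}) defines $P$ and $b$ as continuous functions of $(X,S,T,\delta)$, and (\ref{ode}) is a closed system for $(X,Y,S,T)$. Its right hand side need not be Lipschitz. Nevertheless we have the following lemma, which is proved in Appendix \ref{app}.

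\begin{lem}\label{ivp}
The initial value problem for \textup{(\ref{ode})} has a unique solution. This solution exists for all $\theta$, and depends continuously on the initial values and on $\delta\in[0,\delta_*]$. The functions $X'$ and $Y'$ are locally Lipschitz.
\end{lem}

Let $k$ be the largest integer less than $\sqrt m$. Then $k\ge2$ and $k<\sqrt m<3k$. With $\theta_0=\pi/(2k)$ we therefore have
\begin{equation}\label{signs}
\cos\theta_0>0,\qquad \cos(\sqrt m\,\theta_0)<0 .
\end{equation}
For $a=(a_1,a_2)$ on the unit circle, solve (\ref{ode}) with $(X,Y,S,T)(0)=(a_1,0,a_2,0)$, and put
\[
\Phi_\delta(a)=\bigl(X(\theta_0),S(\theta_0)\bigr)\in\R^2 .
\]
We compute the winding number of this loop about the origin for $\delta=0$ and for $\delta=\delta_*$.

\begin{lem}\label{degzero}
The loop $\Phi_0$ avoids the origin and has winding number $-1$.
\end{lem}

\begin{proof}
When $\delta=0$ we have $S'=-T$ and $T'=S$, so $S(\theta_0)=a_2\cos\theta_0$. If $a_2=0$, then $S\equiv T\equiv0$. In this case $X'=mY$ and $Y'=-X$, so $X(\theta_0)=a_1\cos(\sqrt m\,\theta_0)$.

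Consider $(1-t)\Phi_0(a)+t(-a_1,a_2)$ for $0\le t\le1$. By (\ref{signs}), the second component vanishes only if $a_2=0$, and then the first component is a negative multiple of $a_1=\pm1$. Thus $\Phi_0$ is homotopic to a reflection in $\R^2\setminus\{0\}$.
\end{proof}

\begin{lem}\label{degstar}
The loop $\Phi_{\delta_*}$ avoids the origin and has winding number $+1$.
\end{lem}

\begin{proof}
From (\ref{ode}) and (\ref{alg}) we obtain
\[
(TX+SY)'=b\Bigl(\frac\delta\kappa P^2+S^2+2T^2\Bigr)+(\kappa-\delta)TY .
\]
For $\delta=\delta_*$ we have $\kappa=\delta$, and the right hand side equals $(P^2+S^2+2T^2)^{(m+1)/2}$. This is nonnegative, and it is positive at $\theta=0$ because $a\ne0$. Since $TX+SY$ vanishes at $\theta=0$, it is positive for all $\theta>0$. In particular $(X(\theta),S(\theta))\ne0$ for all $\theta\ge0$. The loops $a\mapsto(X(\theta),S(\theta))$, $0\le\theta\le\theta_0$, form a homotopy in $\R^2\setminus\{0\}$ from the identity to $\Phi_{\delta_*}$.
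\end{proof}

\subsection{The proof of Theorem \ref{profile}} By Lemma \ref{ivp}, $\Phi_\delta(a)$ is continuous in $(\delta,a)$. Lemmas \ref{degzero} and \ref{degstar} therefore yield $\delta\in(0,\delta_*)$ and a unit vector $a$ with $X(\theta_0)=S(\theta_0)=0$.

The system (\ref{ode}) is autonomous. It is invariant under a change of sign of all the unknowns, and under
\[
(X,Y,S,T)(\theta)\mapsto(X,-Y,S,-T)(-\theta).
\]
By uniqueness, $X$ and $S$ are even about $0$ and odd about $\theta_0$, while $Y$ and $T$ have the opposite parities. Hence the solution changes sign under translation by $2\theta_0=\pi/k$, and so it is $2\pi$-periodic.

It follows that $U$ and $\sigma$ are well defined in $\R^2\setminus\{0\}$, with $U\in C^{1,1}_{\rm loc}$ and $\sigma=\A(EU)$. Also $\sigma\not\equiv0$, since $a\neq0$. Finally put
\[
\phi=\frac{r^{1+\delta}S(\theta)}{\delta(1+\delta)} .
\]
By the equations for $S'$ and $T'$, we have $\phi\in C^2(\R^2\setminus\{0\})$ and
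\[
\frac{\phi_r}r+\frac{\phi_{\theta\theta}}{r^2}=r^{\delta-1}P,\qquad \phi_{rr}=r^{\delta-1}S,\qquad -\Bigl(\frac{\phi_\theta}r\Bigr)_r=r^{\delta-1}T .
\]
This says that $\sigma=\cof D^2\phi$. In particular $\dv\sigma=0$ in the sense of distributions, and $U$ is a slow profile.\qed

\section{Pointwise bounds: the proofs of Theorems \ref{intro} and \ref{thmA}}\label{pointwise}

\begin{proof}[Proof of Theorem \ref{intro}]
Apply Lemma \ref{fill} to the profile of Theorem \ref{profile}, and take $u=u_0$, $f=f_0$. Since $\kappa=(2-p-\delta)/(p-1)>0$ and $\omega>0$, only the claim about the resultants needs proof.

Let $\varphi$ be a constant vector field or a skew-symmetric linear field. For $R\ge2$,
\[
\int f\cdot\varphi=\int\A(Eu):E\bigl((1-\chi(x/R))\varphi\bigr).
\]
The integrand on the right is supported in $\{R\le|x|\le2R\}$, where $u=U$. By homogeneity the right hand side is a constant multiple of $R^{\delta}$, respectively $R^{1+\delta}$. The left hand side does not depend on $R$, so both sides vanish.
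\end{proof}

Theorem \ref{thmA} follows from Theorem \ref{profile} and the next proposition.

\begin{prop}\label{propA}
If \textup{(\ref{sym})} or \textup{(\ref{stokes})} has a slow profile in $\R^d$, then the conclusion of Theorem \ref{thmA} holds for that system in every dimension $n\ge d$.
\end{prop}

\begin{proof}
Write $x=(x',x'')\in\R^d\times\R^{n-d}$. With $u_0$ and $f_0$ from Lemma \ref{fill}, put $u(x)=(u_0(x'),0)$ and $f(x)=(f_0(x'),0)$. This is a solution in $\R^n$.

Let $|x'|\ge4$. The integral of $|f|$ over $B(x,t)$ vanishes for $t\le|x'|/2$, and it is at most $Ct^{n-d}$ for all $t$. Therefore, uniformly in $R$,
\[
\mathbf W^R_{1,p}f(x)\lesssim|x'|^{-m(d-p)}=|x'|^{-\kappa-m\delta},\qquad \mathbf I_1^Rf(x)\lesssim|x'|^{1-d}.
\]
The field $U$ cannot vanish identically on the open cone $\{EU\ne0\}$. So there is a ray in $\R^d$ along which
\[
|u(x)|=c|x'|^{-\kappa},\qquad |Eu(x)|^{p-1}=c'|x'|^{1-d+\delta}\qquad(|x'|\ge2),
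\]
with $c,c'>0$. Given $C$, we can choose $x'$ so far out on this ray that, for all $R$, the potential terms in (\ref{W}) and (\ref{I}) are less than half of the left hand sides.

The functions $u$ and $Du$ are bounded and tend to zero as $|x'|\to\infty$. For the point $x$ just chosen, the averages in (\ref{W}) and (\ref{I}) therefore tend to zero as $R\to\infty$. Both inequalities fail for large $R$.
\end{proof}

\section{The Dirichlet problem: the proof of Theorem \ref{thmB}}\label{dirichlet}

\subsection{A reduction} It suffices to find $q>1$ and $c_1,c_2>0$ with the following property.

\medskip
\noindent$(*)$ \textit{There are compactly supported data $f\in L^q(\Omega)\cap W^{-1,p'}(\Omega)$, with $\|f\|_{L^q}$ as small as we please, whose weak solutions satisfy $|\{|Ev|\ge c_1\}|\ge c_2$.}
\medskip

Indeed, let $\lambda=2j/c_1$, and choose $f$ in $(*)$ with $\lambda^{p-1}\|f\|_{L^q}<1/j$. The field $\lambda v$ is the weak solution with datum $\lambda^{p-1}f$. Mollifications of this datum converge to it in $L^q$ and in $W^{-1,p'}$. By (\ref{stab}), a sufficiently fine mollification $f_j$ satisfies (\ref{blow}) with $c=c_2/2$.

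Property $(*)$ is unaffected by translations and dilations of $\Omega$. Given a slow profile $U$ in $\R^d$, we fix $c_0>0$ and a compact set $K\subset\{1\le|x|\le2\}\subset\R^d$ of positive measure on which $|EU|\ge c_0$.

\subsection{Point singularities} The case $n=2$ of Theorem \ref{thmB} is contained in the following proposition.

\begin{prop}\label{propB}
If \textup{(\ref{sym})} or \textup{(\ref{stokes})} has a slow profile in $\R^d$, then the conclusion of Theorem \ref{thmB} holds for that system in dimension $n=d$.
\end{prop}

\begin{proof}
We may assume that $\overline B_2\subset\Omega$. Fix $q>1$ with $q<1/(2-p)$ and $q<d/(d-\delta)$, and let $\tilde U,u_0,f_0$ be as in Lemma \ref{fill}. For $0<\eps<1/4$ put
\[
u_\eps(x)=\eps^{-\kappa}u_0(x/\eps),\qquad f_\eps(x)=\eps^{\delta-d}f_0(x/\eps).
\]
Then $u_\eps$ solves the system with datum $f_\eps$, and $u_\eps=U$ outside $B_{2\eps}$. In particular $f_\eps\in W^{-1,p'}(\Omega)$. Also
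\[
\|f_\eps\|_{L^q}=\eps^{\delta-d+d/q}\|f_0\|_{L^q}\to0\quad\text{as }\eps\to0 .
\]

Let $v$ be the weak solution with datum $f_\eps$, and let $w=u_\eps-\tilde U$. Then $w\in\mathcal V$, and $w=u_\eps$ in $B_1$. Testing the equations for $v$ and $u_\eps$ with $w-v$ shows that Lemma \ref{compare} applies with
\[
H=\A(Ew)-\A(Eu_\eps),\qquad Z=\Omega\setminus B_1 .
\]
On $Z$, the fields $H$ and $Ew$ are bounded and independent of $\eps$.

Now let $2\eps<\rho<1/2$. On $\rho K$ we have $w=U$, so $|Ew|^p\ge c_0^p\rho^{-d-\omega}$ there. Lemma \ref{compare} gives
\[
\bigl|\rho K\cap\{|Ev|\le|Ew|/2\}\bigr|\lesssim\rho^{d+\omega}\lesssim\rho^\omega|\rho K| .
\]
Since $\omega>0$, we can fix $\rho$, independently of $\eps$, so that the left hand side is at most $|\rho K|/2$. Then $|Ev|\ge c_0\rho^{-\kappa-1}/2$ on half of $\rho K$, for all $\eps<\rho/2$. This is $(*)$.
\end{proof}

\subsection{The case $n\ge3$} Here we place the planar profile of Theorem \ref{profile} along many parallel tubes. The profile has infinite energy at its singularity, so we must thicken the singular core before a tube can be cut off.

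Write $x=(x',x'')\in\R^2\times\R^{n-2}$, and extend planar vectors and matrices by zeros. Fix $q\in(1,1/(2-p))$ so close to $1$ that
\begin{equation}\label{beta}
\beta:=2-(2-\delta)q>\omega(q-1).
\end{equation}
This is possible because $\beta=\delta>0$ when $q=1$. Let $u_0$ be as in Lemma \ref{fill}. For $0<\tau<1/8$ put $L=\lceil\tau^{-\omega}\rceil$, and choose $\eps_0\in(0,\tau)$ with $L\eps_0^\beta\le\tau^\beta$.

\textit{Step 1: a core of variable radius.} Let $\xi:\R\to[0,1]$ be smooth, with $\xi=0$ on $(-\infty,0]$ and $\xi=1$ on $[1,\infty)$. Define
\[
\eps=\eps(x'')=\eps_0+\tau\,\xi(|x''|-L),\qquad u(x)=\eps^{-\kappa}u_0(x'/\eps).
\]
Then $\eps\le1/4$ and $|D\eps|+|D^2\eps|\lesssim1$. Outside the core $\mathcal C=\{|x'|<2\eps(x'')\}$ we have $u(x)=U(x')$. Inside $\mathcal C$,
\[
|Du|\lesssim\eps^{-\kappa-1},\qquad|D^2u|\lesssim\eps^{-\kappa-2},\qquad|Eu|\ge\eps^{-\kappa-1}|(Eu_0)(x'/\eps)| .
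\]
The last inequality holds because the right hand side is the norm of the upper left $2\times2$ block of $Eu$. By the two facts in Section \ref{notions}, $\dv\A(Eu)$ is a function which vanishes outside $\mathcal C$, and
\begin{equation}\label{divcore}
|\dv\A(Eu)|\lesssim\eps^{\delta-2}|(Eu_0)(x'/\eps)|^{p-2}\quad\text{in }\mathcal C .
\end{equation}

\textit{Step 2: the load.} Let $\phi$ be as in Theorem \ref{profile}, and put
\[
\phi_*(x)=\chi(x'/\eps)\phi(x'),\qquad F=\A(Eu)-\cof D^2_{x'}\phi_* .
\]
Any field of the form $\cof D^2_{x'}\varphi$ is divergence free in $\R^n$. So $\dv F=\dv\A(Eu)$. Moreover $F$ vanishes outside $\mathcal C$, and $|F|\lesssim\eps^{\delta-1}$. We define
\[
\zeta=1-\xi(|x''|-L-1),\qquad f=-\dv(\zeta F).
\]
Using (\ref{divcore}) and Lemma \ref{fill} b), and integrating first in $x'$, we get
\begin{equation}\label{fnorm}
\int|f|^q\lesssim\int_{|x''|<L+2}\eps^\beta\,dx''\lesssim L^{n-2}\eps_0^\beta+L^{n-3}\tau^\beta\lesssim L^{n-3}\tau^\beta .
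\end{equation}

\textit{Step 3: the comparison field.} Put
\begin{gather*}
\eta=\bigl(1-\chi(x')\bigr)\bigl(1-\xi(|x''|-L-2)\bigr),\qquad w=\eta u,\\
H=\A(Ew)-\cof D^2_{x'}(\eta\phi_*)-\zeta F .
\end{gather*}
The fields $w$, $f$, $H$ are supported in the tube $\mathcal T=\{|x'|\le2,\ |x''|\le L+3\}$, and
\begin{equation}\label{weq}
-\dv\A(Ew)=f-\dv H .
\end{equation}
Where $|x'|<1$ and $|x''|<L+1$ we have $\eta=\zeta=1$, and hence $H=0$. Let $Z$ be the rest of $\mathcal T$. Since $p'(1-\delta)=p(\kappa+1)=2+\omega$, we have
\[
|H|^{p'}+|Ew|^p\lesssim(\eps+|x'|)^{-2-\omega}\quad\text{in }\mathcal T .
\]
At each point of $Z$, either $|x'|\ge1$, or else $L+1\le|x''|\le L+3$ and $\eps\ge\tau$. Consequently
\begin{equation}\label{Hnorm}
\int_Z\bigl(|H|^{p'}+|Ew|^p\bigr)\lesssim L^{n-2}+L^{n-3}\tau^{-\omega}\lesssim L^{n-2}.
\end{equation}

\textit{Step 4: many tubes.} After a translation and a dilation of $\Omega$, we may assume that for every $L\geq1$ the set $L\Omega$ contains $L^2$ disjoint translates of $\mathcal T$. We replace $w$, $f$, $H$ by the sums of their translates, and $Z$ by the union of its translates. Let $v$ be the weak solution in $L\Omega$ with datum $f$.

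For $2\eps_0<\rho<1/2$, let $K_\rho$ be the union of the corresponding translates of $\rho K\times\{|x''|<L\}$. Then $|K_\rho|$ is a constant multiple of $\rho^2L^n$, and $|Ew|\ge c_0\rho^{-\kappa-1}$ on $K_\rho$. By (\ref{weq}), (\ref{Hnorm}) and Lemma \ref{compare},
\[
\bigl|K_\rho\cap\{|Ev|\le|Ew|/2\}\bigr|\lesssim\rho^{2+\omega}L^n\lesssim\rho^\omega|K_\rho| .
\]
We fix a small $\rho$ independent of $\tau$. It follows that there are $c_1,c_2>0$ such that $|\{|Ev|\ge c_1\}|\ge c_2L^n$ for all small $\tau$.

Finally, $\hat v(x)=v(Lx)/L$ is the weak solution in $\Omega$ with datum $\hat f(x)=Lf(Lx)$, and $|\{|E\hat v|\ge c_1\}|\ge c_2$. By (\ref{fnorm}),
\[
\int_\Omega|\hat f|^q\lesssim L^{q-n}\cdot L^2\cdot L^{n-3}\tau^\beta\lesssim\tau^{\beta-\omega(q-1)} .
\]
By (\ref{beta}) this tends to zero with $\tau$. This proves $(*)$, and with it Theorem \ref{thmB}.\qed

\section{An incompressible analogue: the $p$-Stokes system}\label{incomp}

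In view of Propositions \ref{propA} and \ref{propB}, Theorem \ref{thmC} is a consequence of the following result.

\begin{thm}
For each even $d\ge10$ there is $p_d\in(1,2)$ for which \textup{(\ref{stokes})} has a slow profile in $\R^d$. One can take $p_d\to\sqrt2$ as $d\to\infty$.
\end{thm}

We use a field built from a quadratic form, in the spirit of the homogeneous examples of \v Sver\'ak and Yan \cite{SY}. Its degree is chosen so that $|EU|$ is radial, which reduces the system to one algebraic equation.

\begin{proof}
Let $\Lambda$ be a symmetric $d\times d$ matrix with $\Lambda^2=I$ and $\tr\Lambda=0$. Write $r=|x|$, $e=x/r$ and $Q=e\cdot\Lambda e$. For a parameter $y>0$ put
\[
s=d+y,\qquad t=s/y,\qquad \ell=s+2t=t(y+2),\qquad h=t(s+2),
\]
and define
\[
U=r^{-s}(\Lambda x-tQx).
\]
Then $\kappa=s-1>d-1$. Differentiating, we find that
\[
EU=r^{-s}(M-tQI),\qquad M=\Lambda-\frac\ell2\,(e\otimes\Lambda e+\Lambda e\otimes e)+hQ\,e\otimes e .
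\]
Since $\tr M=(h-\ell)Q=tdQ$, the field $U$ is divergence free.

\textit{The choice of $y$.} Using $|\Lambda e|=1$, we compute
\begin{align*}
r^{2s}|EU|^2=|M|^2-t^2dQ^2&=d-2\ell+\frac{\ell^2}2+Q^2\Bigl((h-\ell)^2-\frac{\ell^2}2+2h-t^2d\Bigr)\\
&=d-2+\frac{(\ell-2)^2}2+t^2Q^2g(y),
\end{align*}
where
\[
g(y)=d(d-1)-2-\frac{y^2}2+\frac{4y}{y+d}.
\]
For $d\ge10$,
\[
g(4d/3)=\frac{d^2}9-d+\frac27>0,\qquad g(3d/2)=-\frac{d^2}8-d+\frac25<0 .
\]
We fix $y\in(4d/3,3d/2)$ with $g(y)=0$. Then $|EU|$ is a positive multiple of $r^{-s}$, and
\begin{equation}\label{ranges}
7d/3<s<5d/2,\qquad 5/3<t<7/4 .
\end{equation}

\textit{The choice of $p$.} Write $\nu=(p-1)s=d-1-\delta$. The stress $\A(EU)$ is a constant multiple of $r^{-\nu}(M-tQI)$. A direct calculation gives
\begin{align*}
\dv(r^{-\nu}M)&=r^{-\nu-2}\Bigl[-\Bigl(\nu+\frac\ell2(1+\delta)\Bigr)\Lambda x+\Bigl(\frac\ell2(\nu+2)+h\delta\Bigr)Qx\Bigr],\\
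\nabla(r^{-\nu}Q)&=r^{-\nu-2}\bigl[2\Lambda x-(\nu+2)Qx\bigr].
\end{align*}
The first field is a constant multiple of the second if
\[
\Gamma(\delta):=(d+1-\delta)\Bigl(d-1-\delta+\frac\ell2(\delta-1)\Bigr)-2h\delta=0 .
\]
In that case $U$ solves (\ref{stokes}) with $f=0$, the pressure being a multiple of $r^{-\nu}Q$.

Since $\ell>s>2d$, we have $\Gamma(0)<0$. On the other hand, by (\ref{ranges}),
\[
\Gamma(2)=(d-1)\Bigl(d-3+\frac s2+t\Bigr)-4t(s+2)>(d-1)\Bigl(d-\frac43\Bigr)-14-\frac{s(15-d)}2 .
\]
For $d\ge10$ we have $(d-1)(d-\frac43)-14\ge64$. The quantity $s(15-d)/2$ is negative for $d>15$, and it is at most $\frac54d(15-d)\le62.5$ for $10\le d\le15$. Thus $\Gamma(2)>0$, and $\Gamma$ has a root $\delta\in(0,2)$. We set
\[
p_d=1+\frac{d-1-\delta}{s}\in(1,2).
\]
Then $\omega=p_ds-d=s-1-\delta>0$, so $U$ is a slow profile.

As $d\to\infty$, the equation $g(y)=0$ gives $y/d\to\sqrt2$. Hence $p_d\to1+(1+\sqrt2)^{-1}=\sqrt2$.
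\end{proof}

\appendix
\section{The initial value problem: proof of Lemma \ref{ivp}}\label{app}

Local solutions exist because the right hand side of (\ref{ode}) is continuous. By (\ref{alg}), $|P|^m\le\kappa|X|$. Hence the function $N=X^2+Y^2+|S|^{2m}+|T|^{2m}$ satisfies $|N'|\le CN$ along solutions, uniformly in $\delta\in[0,\delta_*]$. It follows that solutions are global and locally uniformly bounded. It also follows that a solution which vanishes at one point vanishes identically.

Away from $X=S=T=0$, the function $P$ is smooth in $(X,S,T)$. With $\Delta=mP^2+S^2+2T^2$, implicit differentiation of (\ref{alg}) gives
\[
\partial_SP=-\frac{(m-1)PS}{\Delta},\qquad\partial_TP=-\frac{2(m-1)PT}{\Delta},\qquad|\partial_XP|\le\frac\kappa b .
\]
So $P$ is Lipschitz in $(S,T)$, uniformly in $X$. The derivatives of $bS$ and $bT$ with respect to $(P,S,T)$ are bounded by $Cb$. Therefore $bS$ and $bT$ are locally Lipschitz functions of $(X,S,T)$ on all of $\R^3$. In particular, $X'$ and $Y'$ are locally Lipschitz along any solution.

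The right hand side of (\ref{ode}) is thus locally Lipschitz, except possibly at points $(0,Y_0,0,0)$. We have already proved uniqueness at such a point when $Y_0=0$. If $Y_0\ne0$, then $X'=(\kappa+1)Y_0\ne0$ there, and we may use $X$ as the independent variable nearby. The resulting system for $(\theta,Y,S,T)$ has a continuous right hand side which is Lipschitz in the unknowns, uniformly in $X$. Uniqueness follows in this case too.

Continuous dependence on the initial values and on $\delta$ now follows from uniqueness, the uniform bounds, and the Arzel\`a--Ascoli theorem.\qed

\end{document}
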